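\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
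\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Transgression and bounded cohomology]{Chern-Simons transgression, Monod's conjecture and the bounded cohomology of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 22E41, Secondary 11F75, 57R20}
\keywords{Bounded cohomology, comparison map, Chern-Simons form, transgression, stable cohomology}

\begin{abstract}
We classify the connected semisimple Lie groups with finite center that satisfy Monod's isomorphism conjecture. Continuous bounded cohomology agrees with continuous cohomology in all degrees if and only if each noncompact simple factor has real rank one or has Lie algebra $\fsl_3(\R)$, $\so(2k+1,2)$, $\so_5(\C)$, $\fg_{2(2)}$, $\fg_2(\C)$ or $\ff_{4(4)}$. In degrees at most four they agree for every group.

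We also prove a bounded analogue of Borel's theorem on the stable cohomology of $\SL_n$ over the integers of a number field. As a graded vector space, the stable bounded cohomology is an exterior algebra with $r_1\lfloor\frac{d-1}2\rfloor+r_2(d-1)$ generators in degree $2d-1$.

Both results rest on an explicit finite dimensional complex which computes continuous bounded cohomology. We obtain it by coupling invariant forms with their iterated Chern-Simons forms along the flats of the symmetric space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article belongs to the study of \emph{bounded characteristic classes} of flat bundles, which began with the Milnor-Wood inequality and was made systematic by Gromov \cite{Gr}. Let $G$ be a connected semisimple Lie group with finite center and $X=G/K$ its symmetric space. By the van Est theorem, the real continuous cohomology $H^*_c(G)$ is the algebra of invariant forms on $X$. Bounded cochains define the continuous bounded cohomology $H^*_{cb}(G)$ and the \emph{comparison map} $H^*_{cb}(G)\to H^*_c(G)$. Monod's \emph{isomorphism conjecture} \cite[Problem~A]{Mo06} predicts that this map is bijective. It strengthens an earlier conjecture of Dupont \cite{Du79} on surjectivity.

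Surjectivity was proved for Hermitian groups in \cite{HO12}, and in high degrees for most groups in \cite{LW}. The literature on injectivity is confined to low degrees. Degree two is due to Burger and Monod \cite{BM}. Degree three is known for several families, see \cite{BBI,DM,BS}. Degree four was treated for $\SL_2(\R)$ in \cite{HO15} and for real hyperbolic spaces in \cite{BS}; see also \cite{GCQ} for the complex symplectic group. Carrasco and Rodriguez Hertz \cite[Sect.~1.2]{CR} single out finite dimensionality as a weaker open question. Over non-Archimedean fields the analogue of the conjecture is a theorem of Monod \cite{Mo24}.

The same problem governs arithmetic groups. Below twice the rank, their bounded cohomology is that of the ambient Lie group \cite{Mo10,Mo24}. For $\SL_n$ it stabilizes as $n$ grows \cite{Mo04}. But while Borel \cite{Bo74} computed the ordinary stable cohomology, the stable bounded cohomology has been determined only in the lowest degrees.

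We solve two problems. First, we decide for every $G$ whether the isomorphism conjecture holds (Theorem~\ref{thm:class}). Among simple groups of higher rank, it holds exactly for the Lie algebras
\[
\fsl_3(\R),\quad \so(2k+1,2)\ (k\ge1),\quad \so_5(\C),\quad \fg_{2(2)},\quad \fg_2(\C),\quad \ff_{4(4)}.
\]
In degrees at most four it holds for all $G$, and this range is sharp (Theorem~\ref{thm:four}). Secondly, we compute the stable bounded cohomology of $\SL_n$ over $\R$, over $\C$ and over every ring of integers (Theorem~\ref{thm:stable} and Corollary~\ref{cor:borel}). Each of Borel's generators is replaced by an infinite string of generators, with degrees increasing in steps of two. For instance, the stable bounded cohomology of $\SL_n(\Z)$ has Poincar\'e series
\[
\prod_{d\ge3}(1+t^{2d-1})^{\lfloor (d-1)/2\rfloor}=1+t^5+t^7+2t^9+2t^{11}+t^{12}+3t^{13}+\cdots.
\]
Our tool is a formula for $H^*_{cb}(G)$ in terms of the root arrangement and the continuous cohomology of Levi subgroups (Theorem~\ref{thm:formula}). It shows that $H^*_{cb}(G)$ is finite dimensional and vanishes above $\dim X$. One summand of the formula is $H^*_c(G)$, so the task is to understand the others. All these computations are additive. We do not determine cup products or norms.

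The method resembles the construction of Becker's Cheeger-Chern-Simons characters \cite{Be}. There, a characteristic form and its Chern-Simons form are treated as one relative cocycle. This cocycle is pinned down on a universal bundle with contractible total space, and its restriction to a fiber is the transgression. We likewise treat an invariant form and its iterated Chern-Simons forms as one cochain. The straight lines of connections correspond to straight simplices in the flats of $X$. The universal total space corresponds to a simplicial space of flats, which is acyclic with uniform bounds. Finally, the fiber restrictions of the classical Chern-Simons forms of Levi subgroups produce classes in the kernel of the comparison map. As our coefficients are real, we need only the forms and not the characters.

We borrow from several sources. Simplicial de Rham theory and integration over simplices are due to Bott-Shulman-Stasheff and Dupont \cite{BSS,Du76}. The use of tuples that lie in a common flat is due to Bucher and Monod \cite{BuM,Mo24}, and Lemma~\ref{lem:flatmates} adapts Monod's nerve argument for buildings. The cell attachments in Section~\ref{sec:stable} are a rational version of the method of \cite{GKR}. A different transgression in bounded cohomology was introduced by Ott \cite{Ott}.

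Section~\ref{sec:flats} constructs the space of flats and proves its uniform acyclicity. Section~\ref{sec:trans} studies transgression along flats and derives the formula. Section~\ref{sec:class} contains the classification, and Section~\ref{sec:stable} the stable computation. The appendix supplies the de Rham theory of bounded forms.

\section{The space of flats}\label{sec:flats}

In this section we represent bounded cohomology by bounded forms on a space of flats. The complexes $\Omega_b$ and the notion of uniform acyclicity are defined in Appendix~\ref{app}.

\subsection{Conventions}
The spaces $H^*_c(G)$ and $H^*_{cb}(G)$ are computed by the invariant continuous, respectively bounded continuous, functions on $X^{k+1}$, see \cite{Mo01}. So we may assume that $G$ is adjoint and has no compact factors. Fix a torsion free cocompact lattice $\Gamma\subset G$, which exists by \cite{Bo63}.

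Let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition, $\Theta$ the Cartan involution and $o\in X$ the base point. The Killing form and $\Theta$ define a left invariant metric on $G$, which is right $K$-invariant. Let $\fa\subset\fp$ be maximal abelian, $M=Z_K(\fa)$, and $W$ the Weyl group. Roots are restricted roots.

Let $\LL$ be the set of intersections of root hyperplanes in $\fa$, including $0$ and $\fa$. For $\fb\in\LL$ let $\fl_\fb$ and $K_\fb$ be its centralizers in $\fg$ and $K$. Then $K_\fb=MK_\fb^0$ and
\[
\fl_\fb\cap\fp=\fb\oplus\fq_\fb,\qquad \fq_\fb:=[\fl_\fb,\fl_\fb]\cap\fp.
\]
An \emph{$m$-flag} is a chain $f=(\fb_0\subsetneq\dots\subsetneq\fb_m)$ in $\LL$. Let $K(f)$ be its stabilizer in $K$. An element of $K$ that maps a subset of $\fa$ into $\fa$ acts on this subset like an element of $W$, see \cite[Ch.~VII, Prop.~2.2]{He}. Hence $K(f)$ is generated by $K_{\fb_m}$ and the stabilizer of $f$ in $N_K(\fa)$.

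\subsection{The construction}
For $V\in\LL$ consider the closed submanifold
\[
\widetilde Y_k(V):=\{(ge^{t_0},\dots,ge^{t_k})\mid g\in G,\ t_i\in V\}\subset G^{k+1}
\]
with the induced metric. For a flag $f$ let $Y_k(f):=\widetilde Y_k(\fb_0)/K(f)$ be the Riemannian quotient by the diagonal right action. For $n\in N_K(\fa)$, right multiplication by $n^{-1}$ identifies $Y_k(f)$ with $Y_k(nf)$.

\begin{defn}
The \emph{space of flats} $Y$ is the semi-bisimplicial manifold
\[
Y_{m,k}:=\Big(\coprod_{m\text{-flags }f}Y_k(f)\Big)\Big/W .
\]
Its face maps omit a member of the flag or an entry of the tuple.
\end{defn}

A point of $Y_{m,k}$ is a chain of flats $ge^{\fb_0}o\subset\dots\subset ge^{\fb_m}o$ together with $k+1$ points of the smallest one. The face maps and the forgetful maps $Y_{m,k}\to X^{k+1}$ are $G$-equivariant and Lipschitz.

Write $\fg=V\oplus\fg_0\oplus\bigoplus_{\lambda\ne0}\fg_\lambda$. Here the $\fg_\lambda$ are the weight spaces of $V$, and $\fg_0$ is the orthogonal complement of $V$ in $\fl_V$. Decompose the Maurer-Cartan form $\theta=g^{-1}dg$ accordingly. The Maurer-Cartan form of $ge^{t_i}$ is
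\begin{equation}\label{eq:MC}
\tau_i+\theta_0+\sum_{\lambda\neq0} e^{-\lambda(t_i)}\theta_\lambda,\qquad \tau_i:=\theta_V+dt_i .
\end{equation}
In particular, the functions $t_i-t_j$ are Lipschitz on $\widetilde Y_k(V)$.

\begin{lem}\label{lem:geometry}
Each manifold $\Gamma\backslash Y_{m,k}$ has bounded geometry.
\end{lem}

\begin{proof}
By \eqref{eq:MC}, $\widetilde Y_k(V)$ has an orthonormal frame whose coefficients in a left invariant frame of $G^{k+1}$ are constants or the functions $e^{-\lambda(t_i)}(\sum_je^{-2\lambda(t_j)})^{-1/2}$. These are bounded and have bounded derivatives. So the second fundamental form is bounded, and the same holds for $Y_k(f)$ in the homogeneous space $G^{k+1}/K(f)$. By the Gauss equation, $Y_k(f)$ has bounded curvature. Its geodesics have bounded geodesic curvature in the ambient space, so geodesic loops cannot be arbitrarily short. Thus its injectivity radius is positive. Finally, nontrivial elements of $\Gamma$ have displacement bounded below on $X$, hence on $Y_k(f)$.
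\end{proof}

\subsection{Flat tuples}
Let $B=MAN$ be a minimal parabolic subgroup and $F=e^\fa o$.

\begin{lem}\label{lem:cover}
There are $l,R>0$ such that every maximal flat lies in the $R$-neighborhood of a union of $l$ flats $bF$ with $b\in B$.
\end{lem}

\begin{proof}
Let $\alpha$ be a simple root and $B_\alpha=U_\alpha L_\alpha\supset B$ the parabolic subgroup with Levi factor $L_\alpha=Z_G(\ker\alpha)$. Then $L_\alpha o=\ker\alpha\times X_\alpha$, where $X_\alpha$ has rank one. The $L_\alpha$-translates of $F$ are the products of $\ker\alpha$ with geodesics. The $(B\cap L_\alpha)$-translates correspond to the geodesics that end at a certain ideal point. Ideal triangles in $X_\alpha$ are uniformly thin, and $U_\alpha\subset B$. So for $g\in B_\alpha$ the flat $gF$ lies uniformly close to $bF\cup b'F$ for some $b,b'\in B$. By the Bruhat decomposition, $G=B_{\alpha_1}\cdots B_{\alpha_r}$ for a reduced expression of the longest element of $W$. Apply the previous statement $r$ times, starting from the right and absorbing $b,b'$ into the next factor.
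\end{proof}

For the rest of this section fix a nonprincipal ultrafilter on $\mathbb N$. We work with sequences of points and maps, identified if they agree for almost all indices, and we suppress the index. Limits are taken along the ultrafilter, and a sequence in a finite set is constant. The words \emph{bounded} and \emph{Lipschitz} refer to constants that are independent of the index. Equality and boundedness of sequences of maps can be tested on sequences of points, by choosing a bad point for each index.

Let $\mathcal X$ be the set of sequences in $X$ modulo bounded distance. An \emph{apartment} is the subset of $\mathcal X$ defined by a sequence of maximal flats. A tuple in $\mathcal X$ is \emph{flat} if it lies in an apartment.

\begin{lem}\label{lem:flatmates}
The chain complex spanned by the flat tuples has the homology of a point.
\end{lem}

\begin{proof}
For a finite family of apartments, the tuples that lie in one of its members span a subcomplex. By the nerve lemma, it has the homology of the nerve of the family. So it suffices to enlarge any finite family to one with contractible nerve.

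By Lemma~\ref{lem:cover}, finitely many sequences $b_1F,\dots,b_rF$ cover the given sequences of flats up to bounded distance. Their apartments have a common point. Indeed, $b_iF=n_iF$ with $n_i\in N$, and $d(n_ie^to,e^to)\le1$ for $t$ deep in the positive chamber. So their nerve is a simplex.

Now add the given apartments one at a time. Let $F'$ be the next sequence of flats, and let $F_1,\dots,F_s$ be the earlier ones. Choose $R$ so large that the sets $\{x\in F'\mid d(x,F_i)<R\}$ cover $F'$, and that a collection of them intersects whenever the corresponding apartments meet in the apartment of $F'$. For almost all indices, the link of the new vertex is then the nerve of this cover. It is a finite cover of a Euclidean space by open convex sets. So the link is contractible, and the nerve of the family stays contractible.
\end{proof}

\subsection{Uniform acyclicity}
Let $\mathbf C(Y)$ be the total chain complex freely generated by the Lipschitz sequences of singular simplices in the manifolds $Y_{m,k}$. Each generator determines a flat tuple $\sigma\in\mathcal X^{k+1}$. For fixed $k$ and $\sigma$, the generators over $\sigma$ span a double complex $\mathbf C(\sigma)$ in the flag and singular directions.

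Fix $\sigma$. After translation by a sequence in $G$, it is represented by points $e^{a_i}o$ with $a_i\in\fa$ and $\sum a_i=0$. Let $\fb\in\LL$ be the common kernel of the roots that are bounded on all $a_i$. The $a_i$ have bounded distance from $\fb$, so we may assume $a_i\in\fb$. Every nonzero weight of $\fb$ is unbounded on some $a_i$. Put $L:=Z_G(\fb)$. Call a sequence $g\in G$ \emph{admissible} if all $g_i:=e^{-a_i}ge^{a_i}$ are bounded.

\begin{lem}\label{lem:cell}
There are opposite parabolic subgroups $U^\pm L$ with the following property. Every admissible $g$ has a limit in $L$, and the $g_i$ stay in a compact subset of the open cell $U^-U^+L$.
\end{lem}

\begin{proof}
For each nonzero weight $\lambda$ of $\fb$, the $c\in\R^{k+1}$ for which $\lambda(\sum c_ia_i)$ is bounded form a proper subspace. Choose a small $c$ outside these subspaces and put $v=\sum c_ia_i$. Since $\sum a_i=0$, the points $0$ and $\pm v$ are convex combinations of the $a_i$. Let $\mathfrak u^\pm$ be the sum of the weight spaces with $\lambda(v)\to\pm\infty$.

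In a weight basis, the absolute values of the entries of $\Ad(e^{-t}ge^t)$ are convex in $t\in\fb$. Hence $g$ and $e^{\mp v}ge^{\pm v}$ are bounded. Therefore the limit of $\Ad(g)$ preserves each of $\mathfrak u^-$, $\fl_\fb$, $\mathfrak u^+$, and so $\lim g\in L$. It follows that $g=u^-u^+l$ with $l$ bounded. Then $g_i=u_i^-u_i^+l$, where $u_i^\pm=e^{-a_i}u^\pm e^{a_i}$, and $u_i^-u_i^+$ is bounded. In a suitably ordered weight basis, $u_i^-$ and $u_i^+$ are lower and upper unitriangular. By Gaussian elimination their entries are polynomials in those of the product. So they are bounded.
\end{proof}

\begin{lem}\label{lem:normal}
The generators of $\mathbf C(\sigma)$ are exactly the maps
\begin{equation}\label{eq:normal}
s\longmapsto\big[\,g(s)e^{a_0+u_0(s)},\dots,g(s)e^{a_k+u_k(s)}\,\big]\in Y_k(f),
\end{equation}
where $\fb\subset\fb_0$, $u_i(s)\in\fb_0$, $\sum u_i=0$, and all $g_i$ and $u_i$ are bounded and Lipschitz. At any sequence of points, two such presentations differ by right multiplication with a sequence $\kappa\in K$ that normalizes $\fb$.
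\end{lem}

\begin{proof}
Such maps are generators, since $ge^{a_i+u_i}=e^{a_i}g_ie^{u_i}$.

Conversely, a generator has a Lipschitz lift to $\widetilde Y_k(\fb_0)$. Indeed, up to left translation, the simplices in $G^{k+1}/K(f)$ with a given Lipschitz bound form a compact family. Those near a given smooth simplex are lifted by horizontal transport along short geodesics from a lift of that simplex. Write the lift as $(ge^{t_i})_i$ with $\sum t_i=0$. The $t_i$ are Lipschitz.

Evaluate at a vertex. The distances $d(ge^{t_i}o,e^{a_i}o)$ are bounded. By convexity of the distance, the same holds for all convex combinations $\sum c_it_i$ and $\sum c_ia_i$. In particular $g$ is bounded. So the Cartan projections of $e^{\sum c_it_i}$ and $e^{\sum c_ia_i}$ have bounded distance. Thus the standard simplex is covered by the finitely many linear subspaces
\[
\Big\{c\in\R^{k+1}\;\Big|\;\sum c_i(t_i-wa_i)\text{ is bounded}\Big\},\qquad w\in W.
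\]
One of them is all of $\R^{k+1}$. After multiplying the lift by an element of $N_K(\fa)$, we may assume that $u_i:=t_i-a_i$ is bounded. A root that vanishes on $\fb_0$ is then bounded on the $a_i$. Hence $\fb\subset\fb_0$, and we obtain \eqref{eq:normal}.

Two presentations differ by some $\kappa\in K$, which acts on $\fb_m$ like some $w\in W$. All $wa_i-a_i$ are bounded. So $w$ permutes the roots that define $\fb$.
\end{proof}

\begin{lem}\label{lem:local}
The complex $\mathbf C(\sigma)$ has the homology of a point.
\end{lem}

\begin{proof}
First deform $u_i$ linearly to its orthogonal projection to $\fb$. By Lemma~\ref{lem:normal}, this homotopy is Lipschitz and independent of the presentation. It is compatible with singular faces and with omitting members of the flag. Its prism operator therefore retracts $\mathbf C(\sigma)$ to the subcomplex where $u_i\in\fb$.

On this subcomplex, insert $\fb$ at the beginning of the flag if $\fb\ne\fb_0$, and map to zero otherwise. By Lemma~\ref{lem:normal} this is well defined. It is the usual contraction of a poset to its least element. It reduces us to the singular complex of the generators with $f=(\fb)$.

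For these, the element $\kappa$ relating two presentations is a quotient of admissible sequences, so its limit lies in $L$. As $K_\fb$ is open in $N_K(\fb)$, we have $\kappa\in K_\fb$. By Lemma~\ref{lem:cell} and the Cartan decomposition of $L$, we can write uniquely
\[
g=e^{\xi^-}e^{\xi^+}e^{\zeta}h,\qquad \xi^\pm\in\mathfrak u^\pm,\quad \zeta\in\fl_\fb\cap\fp,\quad h\in K_\fb .
\]
Multiply $\xi^\pm$, $\zeta$ and the $u_i$ by a parameter $r\in[0,1]$. This smooth deformation of the open cell commutes with right multiplication by $K_\fb$, so the homotopy is well defined. It also commutes with conjugation by $e^{a_i}$. Since the $g_i$ stay in a compact subset of the cell, the homotopy is bounded and Lipschitz. At $r=0$ it is the constant map to $[e^{a_0},\dots,e^{a_k}]$.
\end{proof}

\begin{thm}[Flat model]\label{thm:model}
The space $Y$ is uniformly acyclic, and $\Omega_b(Y)^G$ computes $H^*_{cb}(G)$. The comparison map is the projection to the component with $k=0$ and $f=(0)$, which is $\Omega(X)^G$.
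\end{thm}

\begin{proof}
Filter $\mathbf C(Y)$ by $k$. By Lemmas~\ref{lem:local} and~\ref{lem:flatmates}, it has the homology of a point. If $Y$ were not uniformly acyclic, there would be reduced cycles of a fixed degree and bounded size whose minimal filling sizes tend to infinity. They would define a nonzero reduced homology class of $\mathbf C(Y)$. The other claims follow from Lemma~\ref{lem:geometry} and Proposition~\ref{prop:app}.
\end{proof}

\section{Transgression}\label{sec:trans}

We now compute the cohomology of $\Omega_b(Y)^G$. We treat one flag at a time and then assemble the results.

\subsection{Transgression along a flat}
Let $V\in\LL$ and let $J\subset K_V$ be a closed subgroup. The invariant forms on $G/J$ are the relative Lie algebra cochains $C^*(\fg,J)$. Consider
\[
\beta:\Delta^k\times\widetilde Y_k(V)\to G,\qquad (s,(ge^{t_i})_i)\mapsto ge^{t(s)},\qquad t(s):=\sum s_it_i .
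\]
For $\omega\in C^*(\fg,J)$ put $I_k\omega:=\int_{\Delta^k}\beta^*\omega$. Thus $I_0\omega=\omega$. If $\omega$ is closed, then $I_1\omega$ is a Chern-Simons form: a primitive of the difference of the two pull-backs of $\omega$. By the Stokes theorem, $I=(I_k)_k$ is a chain map to the total de Rham complex of $\widetilde Y_\bullet(V)/J$, with the usual signs \cite{Du76}.

\begin{defn}
Let $\BB(V,J)\subset C^*(\fg,J)$ consist of the forms $\omega$ such that, for every $v\in V$, the contraction $\iota_v\omega$ vanishes on the centralizer of $v$ in $\fg$.
\end{defn}

By Cartan's formula this is a subcomplex. Let $S$ be a multiset of nonzero weights of $V$, with multiplicities $n_\lambda$. Put
\[
\chi_S:=\sum_{\lambda\in S}\lambda,\qquad V_S:=\bigcap_{\lambda\in S}\ker\lambda\subset V,\qquad \varphi_S(t_0,\dots,t_k):=-\sum_{\lambda\in S}\min_i\lambda(t_i).
\]
Let $\Lambda_S$ be the space of $J$-basic elements of $\Lambda\fg_0^*\otimes\bigotimes_\lambda\Lambda^{n_\lambda}\fg_\lambda^*$. Then $C^*(\fg,J)=\bigoplus_S\Lambda V^*\otimes\Lambda_S$. Restriction to the centralizer of $v$ is the projection to the summands with $v\in V_S$. Hence
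\begin{equation}\label{eq:B}
\BB(V,J)=\bigoplus_S\Lambda(V/V_S)^*\otimes\Lambda_S .
\end{equation}

\begin{prop}[Bounded transgression]\label{prop:trans}
The map $I$ restricts to a quasi-isomorphism $\BB(V,J)\to\Omega_b(\widetilde Y_\bullet(V)/J)^G$.
\end{prop}

\begin{proof}
We first describe the target. Pull a $G$-invariant form back to $G\times V^{k+1}$ and expand it in the $\tau_i$, $\theta_0$ and $\theta_\lambda$. It becomes a sum of terms $\eta\wedge\xi$, where $\xi$ runs through bases of the $\Lambda_S$. Here $\eta$ is a form on $V^{k+1}$ with $dt_i$ replaced by $\tau_i$. The sum descends to $\widetilde Y_k(V)$ if and only if diagonal translation by $v\in V$ multiplies each $\eta$ by $e^{-\chi_S(v)}$.

By \eqref{eq:MC}, the components of $\theta_\lambda$ have norm comparable to $e^{\min_i\lambda(t_i)}$, and the summands are orthogonal. So the form is bounded if and only if each $\eta$ is $O(e^{\varphi_S})$.

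Filter by the degree of $\xi$. By the Maurer-Cartan equation, $d\xi=-\chi_S(\theta_V)\wedge\xi$ modulo higher filtration. This cancels the term that arises from $dt_i=\tau_i-\theta_V$ when we differentiate the coefficients of $\eta$. Moreover, $d\tau_i$ has filtration two. Hence the graded differential is the de Rham differential of $\eta$ on $V^{k+1}$. The rest of the differential is a pointwise linear operator. It is bounded, because $\min\lambda(t_i)+\min\mu(t_i)\le\min(\lambda+\mu)(t_i)$. Thus the graded complex is $\bigoplus_S\mathcal W_S\otimes\Lambda_S$, where $\mathcal W_S$ is the total complex of those forms $\eta$ on $V^{\bullet+1}$ that transform as above and satisfy $\eta,d\eta=O(e^{\varphi_S})$.

Next we check that $I\omega$ is bounded for $\omega\in\BB(V,J)$. We have
\[
\beta^*\theta=\sum_i(s_i\tau_i+t_i\,ds_i)+\theta_0+\sum_{\lambda\ne0} e^{-\lambda(t(s))}\theta_\lambda .
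\]
So $I$ preserves the summands indexed by $S$. By \eqref{eq:B}, we may take $\omega=\lambda_1\wedge\dots\wedge\lambda_j\otimes\xi$ with distinct $\lambda_a\in S$ and $\xi\in\Lambda_S$. The functions $y_\lambda(s):=\lambda(t(s))-\min_i\lambda(t_i)$ are affine and nonnegative on $\Delta^k$, and $-\chi_S(t(s))=\varphi_S-\sum_{\lambda\in S}y_\lambda$. So the coefficient of $\xi$ in $I_k\omega$ is bounded by a constant times a sum of terms
\[
e^{\varphi_S}\int_{\Delta^k}e^{-y_{\mu_1}-\dots-y_{\mu_k}}\,|dy_{\mu_1}\wedge\dots\wedge dy_{\mu_k}|\;\le\;e^{\varphi_S},
\]
where the $\mu_a$ are distinct elements of $S$. Hence $I_k\omega$ is bounded. So is $dI_k\omega$, since $I$ is a chain map.

It remains to show that $I:e^{-\chi_S}\Lambda(V/V_S)^*\to\mathcal W_S$ is a quasi-isomorphism. Suppose that $\chi_S(v)\ne0$ for some $v$. Contraction with the diagonal vector field $v$ acts on both complexes. By Cartan's formula, both are acyclic.

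Now let $\chi_S=0$. Let $V'$ be the orthogonal complement of $V_S$ in $V$. Write
\[
V^{k+1}=V_S^{k+1}\times V'\times\Big\{t'\in(V')^{k+1}\;\Big|\;\sum t_i'=0\Big\},
\]
where the middle factor is diagonal. Then $\varphi_S$ depends only on $t'$. It is positively homogeneous and positive for $t'\ne0$, so $\varphi_S\ge c|t'|$ with $c>0$. The radial homotopy operator in $t'$ therefore preserves the growth condition:
\[
|t'|\int_0^1e^{r\varphi_S}\,dr\le c^{-1}e^{\varphi_S}.
\]
So for each $k$, restriction to $t'=0$ is a quasi-isomorphism. These restrictions commute with the face maps, and we obtain
\[
\mathcal W_S\simeq\Lambda(V')^*\otimes\Omega_b(V_S^{\bullet+1})^{V_S}.
\]
By Proposition~\ref{prop:app}, the last factor computes the bounded cohomology of the amenable group $V_S$. This is $\R$ in degree zero. The restriction of $I\eta$ to $t'=0$ is $\eta\otimes1$, which finishes the proof.
\end{proof}

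\subsection{The Levi complex}
For $\fb\in\LL$ put $\HH^q(\fb):=(\Lambda^q\fq_\fb^*)^{K_\fb}$. In particular, $\HH^q(0)=H^q_c(G)$.

\begin{lem}\label{lem:casimir}
Let $\omega\in\Lambda^q\fp^*$ be $\mathfrak k$-invariant. If $v\in\fp$ commutes with $w_2,\dots,w_q\in\fp$, then $\omega(v,w_2,\dots,w_q)=0$.
\end{lem}

\begin{proof}
Let $(u_a)$ be an orthonormal basis of $\fp$ for the Killing form. Then $\sum_a[[v,u_a],u_a]=v/2$. Apply invariance under $[v,u_a]$ to $\omega(u_a,w_2,\dots,w_q)$ and sum over $a$:
\[
\tfrac12\,\omega(v,w_2,\dots,w_q)=\sum_{j}\sum_a\omega(u_a,w_2,\dots,T_ju_a,\dots,w_q).
\]
Here $T_j=\ad w_j\ad v$, and $T_ju_a$ replaces $w_j$. As $v$ and $w_j$ commute, $T_j$ is symmetric on $\fp$. Hence $\sum_au_a\wedge T_ju_a=0$.
\end{proof}

\begin{defn}
The \emph{Levi complex} of $G$ is the direct sum of the complexes
\[
\EE^m_{j,q}:=\Big(\bigoplus_{\fb_0\subsetneq\dots\subsetneq\fb_m}\Lambda^j(\fb_m/\fb_0)^*\otimes\HH^q(\fb_m)\Big)^W,\qquad m\ge0 .
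\]
The differential $\delta$ is the alternating sum over the omissions of a member of the flag. Omitting $\fb_0$ gives the inclusion $(\fb_m/\fb_1)^*\subset(\fb_m/\fb_0)^*$. Omitting $\fb_m$ gives pull-back by the orthogonal projection $\fb_m\to\fb_{m-1}$, tensored with restriction from $\fq_{\fb_{m-1}}$ to $\fq_{\fb_m}$. The other omissions give the identity.
\end{defn}

By Lemma~\ref{lem:casimir}, applied to $[\fl_{\fb_{m-1}},\fl_{\fb_{m-1}}]$, the map for $\fb_m$ is simply restriction of forms from $\fl_{\fb_{m-1}}\cap\fp$ to $\fl_{\fb_m}\cap\fp$.

We will use the following standard fact. If $\Phi$ is a covariant functor on a poset with least element $p$, then the complex $\prod_{p_0<\dots<p_m}\Phi(p_m)$ is a resolution of $\Phi(p)$. The dual statement holds for contravariant functors and greatest elements.

\begin{thm}[Levi formula]\label{thm:formula}
Let $G$ be a connected semisimple Lie group with finite center. Then
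\[
H^n_{cb}(G)\cong H^n_c(G)\oplus\bigoplus_{\substack{m+j+q=n\\ j\ge1}}H^m(\EE_{j,q}),
\]
and the comparison map is the projection to the first summand.
\end{thm}

\begin{proof}
The map $I$ is natural in the flag and equivariant under $N_K(\fa)$. By Theorem~\ref{thm:model} and Proposition~\ref{prop:trans}, $H^*_{cb}(G)$ is thus computed by the double complex
\[
\BB:=\Big(\bigoplus_f\BB(\fb_0,K_{\fb_m})\Big)^W .
\]
Consider the triple complex
\[
\mathcal D:=\Big(\bigoplus_{\fc_0\subsetneq\dots\subsetneq\fc_l\subset\fb_0\subsetneq\dots\subsetneq\fb_m}C^*(\fl_{\fc_l}/\fc_0,K_{\fb_m})\Big)^W,
\]
where $\fc_l=\fb_0$ is allowed. Its coface maps are inclusions and restrictions.

Fix the flag $\fc_\bullet$. The poset $\{\fb\supset\fc_l\}$ has a least element. So the complex in the $m$-direction resolves
\[
C^*(\fl_{\fc_l}/\fc_0,K_{\fc_l})=\Lambda(\fc_l/\fc_0)^*\otimes\HH^*(\fc_l).
\]
The Lie algebra differential vanishes here, since the pair is symmetric. Hence $\EE\to\mathcal D$ is a quasi-isomorphism.

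Now fix the flag $\fb_\bullet$, and put $V=\fb_0$ and $J=K_{\fb_m}$. Then
\[
C^*(\fl_{\fc_l}/\fc_0,J)=\bigoplus_{S:\ \fc_l\subset V_S}\Lambda(V/\fc_0)^*\otimes\Lambda_S .
\]
For each $S$, the poset $\{\fc\subset V_S\}$ has the greatest element $V_S$. By \eqref{eq:B}, the complex in the $l$-direction resolves $\BB(V,J)$. Hence $\BB\to\mathcal D$ is a quasi-isomorphism.

All these maps commute with evaluation at the flag $(0)$, which induces the comparison map. Finally, $\EE_{0,q}$ resolves $\HH^q(0)$, because $0$ is the least element of $\LL$.
\end{proof}

\begin{cor}\label{cor:kuenneth}
The space $H^*_{cb}(G)$ is finite dimensional and vanishes in degrees above $\dim X$. Moreover, $H^*_{cb}(G_1\times G_2)\cong H^*_{cb}(G_1)\otimes H^*_{cb}(G_2)$.
\end{cor}

\begin{proof}
The dimension of $\fl_\fb\cap\fp$ drops at each step of a flag. So nonzero terms satisfy $j+q\le\dim X-m$. If we allow repetitions in flags, we obtain a cosimplicial graded vector space with normalization $\EE$. For a product of groups it is the levelwise tensor product. Now apply the Eilenberg-Zilber theorem.
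\end{proof}

\subsection{Chern-Simons classes in the kernel}
Let $P$ be an invariant polynomial of degree $d\ge3$ on $\fg$ with complex values, regarded as a symmetric multilinear form. For $v\in\fp$, the polynomial $P_v:=P(v,\cdot,\dots,\cdot)$ is invariant on the centralizer of $v$. Up to a nonzero constant, its Chern-Simons form restricts on a fiber to the transgression form \cite{CS,Be}
\[
T(P_v):=P(v,\theta,[\theta,\theta],\dots,[\theta,\theta]).
\]
This form has degree $2d-3$. Recall that transgression identifies invariant polynomials modulo decomposable ones with the primitive cohomology of the compact form \cite{GHV}.

\begin{prop}\label{prop:CS}
Let $\fs\subset\fg$ be a $\Theta$-stable semisimple subalgebra that commutes with $v\in\fp$. Suppose that the polynomial $P_v-\Theta^*P_v$ on $\fs$ is nonzero modulo decomposables. Then the comparison map of $G$ is not injective in degree $2d-1$.
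\end{prop}

\begin{proof}
We first show that $T(P_v)$ is nonzero on $\fs\cap\fp$. Let $U$ be the simply connected compact dual group of $\fs$, and $x$ the primitive class of $T(P_v)$. If the restriction vanished, the map $u\mapsto u\,\Theta(u)^{-1}$ of $U$ would pull $T(P_v)$ back to zero. But it pulls $x$ back to $x-\Theta^*x\ne0$.

For $\fb\in\LL$ define $\psi_\fb\in\fb^*\otimes\HH^{2d-3}(\fb)\otimes\C$ by $\psi_\fb(w):=T(P_w)|_{\fq_\fb}$. We may assume $v\in\fa$. Let $\fb(v)\in\LL$ be the smallest element containing $v$. By invariance and the Jacobi identity, contraction of $T(P_v)$ with an element of $\fb(v)$ is zero on $\fl_{\fb(v)}$. Hence $\psi_{\fb(v)}\neq0$.

The family $\psi$ is $W$-invariant. It is a $0$-cochain in the complex obtained from $\EE_{1,2d-3}\otimes\C$ by replacing $\fb_m/\fb_0$ with $\fb_m$. For $w\in\fb_0\subset\fb_1$, the form $\psi_{\fb_0}(w)$ restricts to $\psi_{\fb_1}(w)$. Therefore $\delta\psi$ is a cocycle in $\EE^1_{1,2d-3}\otimes\C$. Its value on $(0\subset\fb(v))$ is $\psi_{\fb(v)}\ne0$. Since $\EE^0_{1,2d-3}=0$, it is not a coboundary.
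\end{proof}

\section{The isomorphism conjecture}\label{sec:class}

In this section we decide when the complexes $\EE_{j,q}$ with $j\ge1$ are acyclic. Standard data on real forms can be found in \cite[Ch.~X]{He}.

\subsection{Low degrees}
\begin{lem}\label{lem:vanish}
Let $j\ge1$. Then $\EE^0_{j,q}=0$, and $\EE_{j,q}$ is acyclic for $q\le1$. If $G$ and $K$ have equal rank, then $\EE_{j,q}=0$ for odd $j+q$.
\end{lem}

\begin{proof}
The first claim is clear. In the equal rank case, some element of $K$ acts as $-1$ on $\fp$. It fixes all flags and acts by $(-1)^{j+q}$. Lemma~\ref{lem:casimir} gives $\HH^1(\fb)=0$.

Let $q=0$. Consider the complex $\mathcal F:=(\bigoplus_f\Lambda\fb_m^*)^W$, which resolves $\R$. Let $\mathcal T(W)$ be its subcomplex supported on flags with $\fb_0=0$. We show by induction on $\dim\fa\ge1$ that $\mathcal T(W)$ is acyclic.

Filter $\mathcal F$ by $\dim\fb_0$. The orbit of $\fb$ contributes the invariants of a finite group in $\Lambda\fb^*\otimes\mathcal T(W_\fb)$. Here $W_\fb$ is the pointwise stabilizer of $\fb$, a reflection group on $\fb^\perp$. For $0\ne\fb\ne\fa$, this contribution is acyclic by induction. For $\fb=\fa$ it is $(\Lambda\fa^*)^W=\R$, by \cite{So}. The cohomology of $\mathcal F$ maps isomorphically to this quotient. So the remaining piece $\mathcal T(W)$ is acyclic.

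Filter $\EE_{j,0}$ in the same way. Its graded pieces are direct summands of the $\mathcal T(W_\fb)$ with $\fb\ne\fa$, so it is acyclic.
\end{proof}

\begin{thm}[Low degrees]\label{thm:four}
For every connected semisimple Lie group with finite center, the comparison map is an isomorphism in degrees at most four.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:kuenneth} we may assume that $G$ is simple. By Lemma~\ref{lem:vanish}, only $(m,j,q)=(1,1,2)$ can contribute to the kernel, and only in the unequal rank case. We show that then $\HH^2(\fb)=0$ for all $\fb$.

A nonzero element of $\HH^2(\fb)$ restricts to a nonzero multiple of the K\"ahler form on some Hermitian factor. So it is nonzero on the hyperbolic plane of a long root $\alpha$ of this factor, and $\alpha$ has multiplicity one. The simple algebras of unequal rank are the complex ones, $\fsl_n(\mathbb H)$, $\fe_{6(-26)}$, $\fsl_n(\R)$ with $n\ge3$, $\so(p,q)$ with $pq$ odd, and $\fe_{6(6)}$. Roots of multiplicity one occur only in the last three cases. There, each of them lies in a subalgebra $\fsl_3(\R)$ generated by root spaces. A diagonal sign matrix in $\SL_3(\R)$ gives an element of $M$ that acts by $-1$ on $\fg_\alpha$. It reverses the orientation of the plane, which contradicts $M$-invariance.
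\end{proof}

\subsection{The classification}
\begin{thm}[Classification]\label{thm:class}
Let $G$ be a connected semisimple Lie group with finite center. The comparison map is an isomorphism in all degrees if and only if every noncompact simple ideal of $\fg$ has real rank one or is one of
\[
\fsl_3(\R),\quad \so(2k+1,2)\ (k\ge1),\quad \so_5(\C),\quad \fg_{2(2)},\quad \fg_2(\C),\quad \ff_{4(4)}.
\]
\end{thm}

\begin{proof}
By Corollary~\ref{cor:kuenneth} we may assume that $G$ is simple. By Lemma~\ref{lem:vanish} we need only consider $j\ge1$ and $q\ge2$. Then $\HH^q(\fa)=0$, which settles rank one. Below, $\ell$ and $\Pi$ denote lines and planes in $\LL$. The \emph{type} of $\fb$ is the type of the restricted root system of $\fl_\fb$.

\emph{Step 1: Direct computations in rank two.} Here $\EE_{j,q}$ consists of the single term $(\bigoplus_\ell\ell^*\otimes\HH^q(\ell))^W$, with $m=j=1$. For $\so(2k+1,2)$ and $\fg_{2(2)}$, each $\fq_\ell$ belongs to a real hyperbolic space of even dimension. These algebras have equal rank, so the term vanishes. For $\fsl_3(\R)$ we saw that $\HH^2(\ell)=0$. For $\so_5(\C)$ and $\fg_2(\C)$, only the volume form of hyperbolic $3$-space occurs. The element $-1\in W$ reverses $\ell$. It preserves this form, because it acts complex linearly on $\fsl_2(\C)$. So the term vanishes again.

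For $\fsl_3(\C)$, $\fsl_3(\mathbb H)$ and $\fe_{6(-26)}$, the stabilizer of $\ell$ in $W$ fixes $\ell$ pointwise. The group $K_\ell$ is connected, as $K/K_\ell$ is a simply connected projective plane. So the volume form of $\fq_\ell$ yields a class in the kernel, of degree $5$, $7$ and $11$ respectively.

\emph{Step 2: The other classical algebras.} We apply Proposition~\ref{prop:CS}. Traces refer to the defining complex representation.

For $\fsl_n$ over $\R$, $\C$ or $\mathbb H$ with $n\ge4$, take $P=\tr x^4$, $v=\operatorname{diag}(1,1,1,-3,0,\dots)$ and $\fs=\fsl_3(\R)$. Every other classical algebra of rank at least three contains $\mathfrak{gl}_3(\R)$, acting on an isotropic subspace and its dual. There take $P=\tr x^4$, $v=1\in\mathfrak{gl}_3(\R)$ and $\fs=\fsl_3(\R)$. For $\mathfrak{sp}(p,2)$ with $p\ge2$ and for $\so^*(10)$, do the same with $\mathfrak{gl}_2(\mathbb H)$. In all these cases $P_v|_\fs$ is a nonzero multiple of $\tr x^3$, which is indecomposable and odd under $\Theta$. For $\mathfrak{su}(p,2)$ with $p\ge2$, use $\mathfrak{gl}_2(\C)$ and $P=\tr x^3$. Then $P_v=2i\operatorname{Im}\tr x^2$ on $\fsl_2(\C)$, which is again odd.

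Finally consider $\so(p,q)$ with even $p,q\ge2$ and $p+q=2d\ge6$. Let
\begin{equation}\label{eq:Pf}
P=c\cdot\operatorname{Pf}+P',\qquad c\ne0,
\end{equation}
where $P'$ is $\mathrm O(p,q)$-invariant. Take $0\ne v\in\so(1,1)$ and $\fs=\so(p-1,q-1)$. On $\fs$, the involution $\Theta$ is conjugation by a matrix of determinant $-1$. So $P_v-\Theta^*P_v$ is a nonzero multiple of the Pfaffian of $\fs$. This covers $\so(2k,2)$ with $k\ge2$, the last classical case.

\emph{Step 3: Type $E$.} By Berger's list \cite{Ber} there are inclusions
\begin{gather*}
\so(8,2)\subset\fe_{6(-14)},\qquad\so(6,4)\subset\fe_{6(2)},\\
\so(6,6)\subset\fe_{7(7)},\qquad\so(8,4)\subset\fe_{7(-5)},\qquad\so(10,2)\subset\fe_{7(-25)},\\
\so(8,8)\subset\fe_{8(8)},\qquad\so(12,4)\subset\fe_{8(-24)},
\end{gather*}
which we may take to be $\Theta$-stable. The smallest representations restrict as $27=16+10+1$, $56=32+12+12$ and $248=128+120$. Each contains exactly one half-spin representation of $\so_{2d}$, where $d=5,6,8$. In a half-spin representation, the monomial $x_1\cdots x_d$ occurs in $\tr x^d$ with coefficient $\pm d!/2$. So $P=\tr x^d$ restricts to a polynomial of the form \eqref{eq:Pf}, and Proposition~\ref{prop:CS} applies. The same $P$, $v$, $\fs$ work for $\fe_6(\C)$, $\fe_7(\C)$ and $\fe_8(\C)$.

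For $\fe_{6(6)}$ use the subalgebra $\fsl_6(\R)$, with $27=\Lambda^2\R^6+2(\R^6)^*$. Modulo decomposables, $P=\tr x^6$ restricts to $(6-2^5+2)\tr x^6=-24\tr x^6$. Take $v=\operatorname{diag}(1,1,1,1,1,-5)$ and $\fs=\fsl_5(\R)$. Then $P_v\equiv-24\tr x^5$, which is indecomposable and odd.

\emph{Step 4: Type $F_4$.} Suppose that $\HH^q(\fb)=0$ whenever $\dim\fb\ge3$. Then only $j=1,2$ occur. The complex $\EE_{2,q}$ is
\begin{equation}\label{eq:j2}
\Big(\bigoplus_\Pi\Lambda^2\Pi^*\otimes\HH^q(\Pi)\Big)^W\longrightarrow\Big(\bigoplus_{\ell\subset\Pi}\Lambda^2\Pi^*\otimes\HH^q(\Pi)\Big)^W,
\end{equation}
in degrees $m=1,2$. In $\EE_{1,q}$ we cancel the terms of the flags $(\ell\subset\Pi)$ against their images. This leaves
\begin{equation}\label{eq:j1}
\Big(\bigoplus_\ell\ell^*\otimes\HH^q(\ell)\oplus\bigoplus_\Pi\Pi^*\otimes\HH^q(\Pi)\Big)^W\longrightarrow\Big(\bigoplus_{\ell\subset\Pi}\ell^*\otimes\HH^q(\Pi)\Big)^W.
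\end{equation}
The roots of $F_4$ are $\pm e_i$, $\pm e_i\pm e_j$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$.

For $\ff_4(\C)$ take $q=6$. Only the planes of type $A_1\times A_1$ contribute to \eqref{eq:j2}. They are conjugate to $\Pi=\{(a,a,c,0)\}$. The line $\HH^6(\Pi)$ is spanned by the product of two volume forms. The stabilizer of $\Pi$ acts trivially on it, since the two roots have different lengths. The reflection $c\mapsto-c$ lies in $W$, so the source of \eqref{eq:j2} vanishes. The lines in $\Pi$ are $a=0$, $c=0$, $c=\pm a$ and $c=\pm2a$. Reflection in the line $c=a$ maps $c=0$ to $c=4a$, and so does its negative. Hence the stabilizer of the line $c=a$ and of $\Pi$ preserves the orientation of $\Pi$. So the target of \eqref{eq:j2} is nonzero, and the comparison map has a kernel in degree $10$.

For $\ff_{4(4)}$, the group $M$ realizes all sign changes on the simple root spaces. It thus reverses the area form of any $A_1$-factor of a Levi subalgebra while fixing the other factors. It also reverses the K\"ahler form $\kappa$ in type $B_2$. So in positive degrees, $\HH^*(\fb)$ vanishes in types $A_1$ and $A_1\times A_1$. It is spanned by $\kappa^2$ in type $B_2$, and by the invariant $5$-form of $\fsl_3(\R)$ in types $A_2$ and $A_2\times A_1$. In types $B_3$ and $C_3$ it lives in even degrees. As $\ff_{4(4)}$ has equal rank, only $(j,q)=(2,4)$ and $(1,5)$ remain.

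A plane of type $B_2$ is conjugate to $\R e_1+\R e_2$. Each of its four lines is the mirror of a reflection in $W$ that preserves the plane. Such reflections fix $\kappa^2$. So both terms of \eqref{eq:j2} vanish for $q=4$.

A plane $\Pi$ of type $A_2$ is the Cartan subspace of a second $\fsl_3(\R)$, which commutes with the first. Its Weyl group $S_3$ acts trivially on $\HH^5(\Pi)$ and has no invariants in $\Pi^*$. So the planes do not contribute to the source of \eqref{eq:j1}. The branching $52=(8,1)+(1,8)+(3,6)+(\bar3,\bar6)$ shows that the lines in $\Pi$ are the three root lines and the three mirrors of $S_3$. A root line is reversed by a reflection in $S_3$, so it does not contribute to the target. The mirrors have type $A_2\times A_1$. Conversely, a line $\ell$ of this type lies in a unique plane $\Pi$ of type $A_2$, and $\HH^5(\ell)\to\HH^5(\Pi)$ is bijective. Thus \eqref{eq:j1} is an isomorphism for $q=5$.
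\end{proof}

\section{Stable bounded cohomology}\label{sec:stable}

In this section we evaluate the Levi formula for $\SL_n(\mathbb F)$, where $\mathbb F=\R$ or $\C$. The index $e$ runs over the positive integers if $\mathbb F=\C$, and over the odd ones if $\mathbb F=\R$. Define the exterior algebra
\[
\Lambda_{\mathbb F}:=\Lambda(x_{e,k}\mid e\ge2,\ k\ge0),\qquad\deg x_{e,k}=2e-1+2k .
\]

\subsection{The Levi complex as a bar construction}
Let $K_n$ be $\mathrm O(n)$ or $\mathrm U(n)$, and $\fp_n$ the space of Hermitian $n\times n$ matrices over $\mathbb F$. Then $(\Lambda\fp_n^*)^{K_n}$ is the exterior algebra on real multiples of the forms $i^{e-1}\tr\theta^{2e-1}$ with $e\le n$, see \cite{GHV,Bo74}. These forms are additive under block sums, and they vanish for $e>n$.

Let $\EE(n)$ be the Levi complex of $\SL_n(\mathbb F)$, formed with $K_n$ in place of $K$. This changes nothing for $\mathbb F=\C$. For $\mathbb F=\R$ it changes nothing when $q<n$. Indeed, the additional invariants of $\mathrm S(\prod\mathrm O(n_a))$ are multiples of the product of the Euler forms of all blocks.

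Under block sum, the duals $R_n$ of the spaces $(\Lambda\fp_n^*)^{K_n}$ form the graded commutative algebra
\[
R=\bigoplus_{n\ge0}z^n\Lambda(x_e\mid e\le n),\qquad\deg z=0,\quad\deg x_e=2e-1 .
\]
We call $n$ the \emph{weight}. Contraction with the identity matrix is dual to the derivation $D=x_1z\,\partial/\partial z$ of degree one. On the ideal $R_+$ of positive weight, $D$ is \emph{exact}: its kernel equals its image.

A \emph{$D$-algebra} is a graded commutative chain algebra $(A,\partial)$ in nonnegative degrees, with a derivation $D$ of degree one such that $D^2=0$ and $D\partial+\partial D=0$. Put $QA:=A/(A\cdot DA)$. Let $\Sym_+$ be the augmentation ideal of the graded symmetric algebra. If $A$ has a weight grading with $\R$ in weight zero, let $\operatorname{Bar}(A)$ be the total complex of the simplicial object
\[
m\longmapsto Q\Sym\big(\underbrace{\Sym_+\cdots\Sym_+}_{m}A_+\big).
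\]
Its face maps are the multiplications at the various levels.

\begin{lem}\label{lem:bar}
The weight $n$ part of $\operatorname{Bar}(R)$ is quasi-isomorphic to the dual of $\EE(n)$.
\end{lem}

\begin{proof}
Allow repetitions in flags. A flag is then a chain $\pi_0,\dots,\pi_m$ of successively finer partitions of $\{1,\dots,n\}$. Its coefficient space consists of the invariant forms on the block diagonal matrices for $\pi_m$ that are annihilated by contraction with the identity matrix of each block of $\pi_0$. The dual space is
\[
\bigotimes_{b\in\pi_0}\operatorname{coker}\Big(D\text{ on }\bigotimes_{b'\in\pi_m,\ b'\subset b}R_{|b'|}\Big).
\]
Permutations within a block of $\pi_m$ act trivially. Summing over all chains and taking $S_n$-coinvariants therefore gives the weight $n$ part of $\Sym(U/DU)=Q\Sym U$, where $U=\Sym_+\cdots\Sym_+R_+$. Omitting a partition corresponds to multiplication at its level.
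\end{proof}

\subsection{The stable range}
We use two standard facts on real chain complexes in nonnegative degrees.
\begin{enumerate}
\item[(a)] Let a quasi-isomorphism commute with exact operators of degree one that anticommute with $\partial$. Then it induces a quasi-isomorphism of their cokernels. This follows by induction on the degree from $0\to(U/DU)[1]\to U\to U/DU\to0$, applied to the mapping cone $U$.
\item[(b)] Consider augmented chain algebras that are free as graded commutative algebras, with generators of positive degree. A map between them is a quasi-isomorphism if and only if it is one on indecomposables. This follows from the filtration by word length and induction on the degree.
\end{enumerate}

\begin{lem}\label{lem:cells}
There is a weight preserving quasi-isomorphism of $D$-algebras $A\to R$ with
\[
A=\R[z]\otimes\Lambda(Dz)\otimes\Sym(E\oplus DE).
\]
Here $DE$ is a shifted copy of $E$. The space $E$ has weights $n\ge2$, and its weight $n$ part lies in degrees at least $3n/2$.
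\end{lem}

\begin{proof}
The map $\R[z]\otimes\Lambda(Dz)\to R$ is bijective in weights $0$ and $1$. Let $n\ge2$. Suppose that we have constructed $A'\to R$ with generators of weight less than $n$, and that it is a quasi-isomorphism in these weights.

Multiplication by $z$ is injective on $A'$ and $R$. So in weight $n$, the mapping cone has the homology of the cone of $A'/z\to R/z$. In this weight, $R/z$ lies in degrees at least $2n-1\ge3n/2$, and $A'/z$ lies in degrees at least $1+3(n-1)/2$. The latter is shifted up by one in the cone. Hence the cone has no homology in weight $n$ below degree $3n/2$.

Represent a basis of its lowest homology group by pairs $(y,r)$, with $y\in A'$ a cycle and $r\in R$. For each pair adjoin free generators $w\mapsto r$ and $Dw\mapsto Dr$, with $\partial w=y$ and $\partial Dw=-Dy$. This kills that homology group and does not affect lower degrees or weights. Continue through all degrees, and then through all weights.
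\end{proof}

\begin{thm}[Stable bounded cohomology]\label{thm:stable}
There are isomorphisms
\[
H^q_{cb}(\SL_n(\C))\cong\Lambda^q_\C\quad\text{for }q\le 3n/2,\qquad H^q_{cb}(\SL_n(\R))\cong\Lambda^q_\R\quad\text{for }q<n,
\]
where the superscript on the right denotes the total degree.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:formula} and Lemma~\ref{lem:bar}, it suffices to compute the homology of $\operatorname{Bar}(R)$ in weight $n$ and degree $q\le3n/2$.

Let $A$ be as in Lemma~\ref{lem:cells}. The functor $\Sym_+$ preserves quasi-isomorphisms and exactness of $D$. By (a), the map $\operatorname{Bar}(A)\to\operatorname{Bar}(R)$ is a quasi-isomorphism. So is the augmentation $\operatorname{Bar}(A)\to QA$. To see this, filter by word length in the generators of $A$. The filtration is finite in each weight. On the graded object, $A_+$ is $\Sym_+$ of a complex, and the augmented simplicial object has an extra degeneracy.

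Now $QA=\R[z]\otimes\Sym E$. Put $\bar A:=A/(z-1,Dz)=\Sym(E\oplus DE)$. Setting $z=1$ identifies the weight $n$ part of $QA$ with the span of the monomials of weight at most $n$ in $Q\bar A=\Sym E$. This subcomplex contains all elements of degree less than $3(n+1)/2$. So for $q\le3n/2$ its homology is $H_q(Q\bar A)$.

Since $z-1$ is not a zero divisor in $A$ or $R$, the map $A/(z-1)\to R/(z-1)=\Lambda(x_e\mid e\ge1)$ is a quasi-isomorphism. It sends $Dz$ to $x_1$, and multiplication by these elements is exact. By (a) we obtain a quasi-isomorphism of $D$-algebras
\[
\bar A\longrightarrow\Lambda(x_e\mid e\ge2),
\]
with $D=0$ on the target.

Let $E'$ be spanned by the $x_{e,k}$ with $e\ge2$ and $k\ge0$. Define a $D$-algebra $A''=\Sym(E'\oplus DE')$ by
\[
\partial x_{e,0}=0,\qquad\partial x_{e,k+1}=Dx_{e,k}.
\]
Send $x_{e,0}$ to $x_e$ and all other generators to zero. This is a surjective quasi-isomorphism $A''\to\Lambda(x_e\mid e\ge2)$. We can thus lift the map from $\bar A$, generator by generator of $E$, to a quasi-isomorphism of $D$-algebras $\bar A\to A''$. By (b), its linear part $E\oplus DE\to E'\oplus DE'$ is a quasi-isomorphism. By (a), so is $E\to E'$. By (b) again, so is $Q\bar A\to QA''$. Finally, $QA''$ is $\Lambda_{\mathbb F}$ with zero differential.
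\end{proof}

\begin{rem}
There are $d-1$ generators of $\Lambda_\C$ in degree $2d-1$. This is the number of products $\mathcal L_e(z)\log^{d-e}|z|$ with $2\le e\le d$, where $\mathcal L_e$ is the single valued polylogarithm. For $d=3$ it agrees with Goncharov's theorem \cite{Go} that the continuous solutions of his trilogarithm equation are spanned by $\mathcal L_3(z)$ and $\mathcal L_2(z)\log|z|$. We neither use nor prove an identification of our classes with these functions.
\end{rem}

\subsection{Arithmetic groups}
\begin{cor}[Bounded Borel theorem]\label{cor:borel}
Let $\mathcal O$ be the ring of integers of a number field with $r_1$ real and $r_2$ complex places. In degrees less than $n$, there is an isomorphism of graded vector spaces
\[
H^*_b(\SL_n(\mathcal O);\R)\cong\Lambda_\R^{\otimes r_1}\otimes\Lambda_\C^{\otimes r_2}.
\]
The right hand side is an exterior algebra with $r_1\lfloor\frac{d-1}2\rfloor+r_2(d-1)$ generators in degree $2d-1$.
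\end{cor}

\begin{proof}
Let $n\ge2$ and $G=\SL_n(\R)^{r_1}\times\SL_n(\C)^{r_2}$. By Monod's invariance theorem \cite{Mo10,Mo24}, we have $H^q_b(\SL_n(\mathcal O);\R)\cong H^q_{cb}(G)$ for $q<2(r_1+r_2)(n-1)$. Now apply Corollary~\ref{cor:kuenneth} and Theorem~\ref{thm:stable}.
\end{proof}

\appendix
\section{Bounded forms}\label{app}

Here we collect the de Rham theory used above. The arguments are standard; compare \cite{ABW} for Lemma~\ref{lem:deRham}.

A Riemannian manifold $Z$ has \emph{bounded geometry} if it is complete, with bounded sectional curvature and positive injectivity radius. Let $\Omega_b(Z)$ be the complex of smooth forms $\omega$ such that $\omega$ and $d\omega$ are bounded. A real cochain on the Lipschitz singular simplices is \emph{moderate} if, for each $N$, it is bounded on the $N$-Lipschitz simplices. An integral chain has \emph{size} at most $N$ if it is a signed sum of at most $N$ such simplices.

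For a semi-simplicial or semi-bisimplicial manifold with Lipschitz face maps, the same notation refers to total complexes. It is \emph{uniformly acyclic} if every reduced cycle bounds a chain whose size is bounded in terms of the degree and the size of the cycle. For example, $X^{\bullet+1}$ is uniformly acyclic. Indeed, inserting $o$ as first entry contracts its chains to those of a point.

\begin{lem}\label{lem:deRham}
If $Z$ has bounded geometry, integration is a quasi-isomorphism from $\Omega_b(Z)$ to the moderate cochains.
\end{lem}

\begin{proof}
Choose a small $r>0$ and cover $Z$ by the $r$-balls around a maximal $r/2$-separated set. This cover has bounded multiplicity, a positive Lebesgue number, and a partition of unity with uniformly bounded gradients. Nonempty intersections are convex, and their geodesic contractions are uniformly Lipschitz. The number of subdivisions needed to make an $N$-Lipschitz simplex subordinate to the cover depends only on $N$ and its dimension. So we may restrict moderate cochains to simplices that lie in one of the balls.

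Form the \v Cech double complexes of forms and of cochains, with bounds that are uniform over all intersections. In the \v Cech direction they resolve the two complexes in question. For forms, use the partition of unity. For cochains, choose a ball for each simplex. In the other direction, the geodesic contractions show that both resolve the bounded cochains on the nerve. Integration induces the identity on the latter.
\end{proof}

\begin{prop}\label{prop:app}
Let $(G,X,\Gamma)$ be as in Section~\ref{sec:flats}, or let $G=X$ be a Euclidean vector space with a lattice $\Gamma$.
\begin{enumerate}
\item[(i)] The complex $\Omega_b(X^{\bullet+1})^G$ computes $H^*_{cb}(G)$. Its projection to $\Omega(X)^G$ induces the comparison map.
\item[(ii)] Let $Z$ be a uniformly acyclic semi-bisimplicial manifold with an isometric $G$-action and an equivariant Lipschitz augmentation to $X^{\bullet+1}$. Suppose that all $\Gamma\backslash Z_{m,k}$ have bounded geometry. Then $\Omega_b(X^{\bullet+1})^G\to\Omega_b(Z)^G$ is a quasi-isomorphism.
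\end{enumerate}
\end{prop}

\begin{proof}
The Lipschitz chains of $Z$, those of $X^{\bullet+1}$, and $\Z[\Gamma^{\bullet+1}]$ are uniformly acyclic free $\Z\Gamma$-resolutions of $\Z$. Construct chain maps and homotopies between them in the usual way, always choosing fillings of minimal size. They map chains of bounded size to chains of bounded size. Hence any equivariant, augmentation preserving chain map with this property induces a quasi-isomorphism of $\Gamma$-invariant moderate cochains.

Together with Lemma~\ref{lem:deRham}, this shows that
\[
\Omega_b(Z)\longleftarrow\Omega_b(X^{\bullet+1})\longrightarrow C_b(X^{\bullet+1})
\]
are quasi-isomorphisms on $\Gamma$-invariants. Here the second map is the projection to functions. We also use that $C_b(X^{\bullet+1})^\Gamma$ computes $H^*_b(\Gamma)$ by evaluation on an orbit \cite{Mo01}.

Averaging over the compact space $\Gamma\backslash G$ retracts $\Gamma$-invariants onto $G$-invariants and commutes with both maps. So both are quasi-isomorphisms on $G$-invariants. Without bounds, the projections of $\Omega(X^{\bullet+1})^G$ to functions and to $\Omega(X)^G$ are the quasi-isomorphisms that define the van Est isomorphism. This gives the statement on the comparison map.
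\end{proof}

\end{document}
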